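\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\Tsp}{T^\infty_{\rm span}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{maintheo}{{\sc Theorem}}
\newtheorem{maincor}{{\sc Corollary}}
\newtheorem{lem}{{\sc Lemma}}[section]
\newtheorem{prop}[lem]{{\sc Proposition}}

\title[A formula for the lifespan]{The Cauchy problem for the homogeneous
Monge--Amp\`ere equation: a formula for the lifespan}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the smooth lifespan of the Cauchy problem for geodesics of K\"ahler metrics, for arbitrary smooth data on any compact K\"ahler manifold. A solution exists up to time $T$ exactly when an explicit Hermitian form, built from the linearized Hamiltonian flow of the initial velocity, is nonnegative near every point. For toric data this is convexity of the symplectic potential. We deduce a priori estimates, a bound for the lifespan by Lyapunov exponents, and a classification of smooth geodesic rays on Riemann surfaces. In dimension two we construct a smooth ray whose Hamiltonian flow has a solenoid as an orbit closure.
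\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $(M,J,\omega)$ be a compact connected K\"ahler manifold of complex dimension $n$, and let $f\in C^\infty(M)$. This article concerns the initial value problem for geodesics in the space of K\"ahler metrics,
\begin{equation}\label{IVP}
\ddot\varphi_s=|\nabla\dot\varphi_s|^2_{\omega_s},\qquad
\omega_s:=\omega+dd^c\varphi_s>0,\qquad
\varphi_0=0,\quad \dot\varphi_0=f .
\end{equation}
By Semmes and Donaldson \cite{S,D}, this is a Cauchy problem for the homogeneous complex Monge--Amp\`ere equation (HCMA) on the product of $M$ and a strip. Its {\it smooth lifespan} $\Tsp\in[0,\infty]$ is the supremum of those $T$ for which there is a smooth solution on $[0,T)\times M$.

Rubinstein and Zelditch \cite{RZ1,RZ2,RZ3} set out to decide which data admit solutions, to construct the solutions, to find their lifespan, and to identify the directions of infinite rays. For toric data the Legendre transform turns \eqref{IVP} into a line of symplectic potentials $u_0+s\dot u_0$. They proved that the resulting function solves the equation only while $u_0+s\dot u_0$ is convex \cite{RZ2}, and that this convex lifespan equals $\Tsp$ \cite{RZ3}.

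For general data they showed that a solution exists if and only if all Hamiltonian orbits of $f$ continue holomorphically in $M$ to a strip, and the resulting maps of $M$ are diffeomorphisms \cite[Theorem 1.1]{RZ3}. These are global nonlinear conditions, and checking them amounts to constructing the solution. We replace them by one local convexity condition on the Cauchy data.

Define $X$ by $\iota_X\omega=df$, and let $h_t$ be its flow. For $x\in M$, consider smooth compactly supported fields $a(t)\in T^{1,0}_{h_t(x)}M$, $t\in\RR$, and put
\begin{equation}\label{Q}
Q_{x,T}(a):=\pi\int|a(t)|^2dt
-i\;{\rm p.v.}\!\iint
\frac{\langle dh_{t-t'}\,a(t'),a(t)\rangle}{\sigma_T(t-t')}\,dt\,dt' .
\end{equation}
Here $\langle\,,\rangle$ is the Hermitian product on $TM\otimes\CC$, and
$$
\sigma_T(r):=\frac{2T}{\pi}\sinh\frac{\pi r}{2T},\qquad \sigma_\infty(r):=r .
$$
Let $\mu_x(t):=(\partial h_t)^{-1}\bar\partial h_t$ be the Beltrami coefficient of $h_t$ at $x$. In a unitary frame it belongs to the Siegel disc $\DD$ of complex symmetric $n\times n$ matrices of operator norm less than $1$. Write $\tau=s+it$ and $\Sigma_T:=\{0<\Re\tau<T\}$.

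\begin{maintheo}\label{Main}
For $T\in(0,\infty]$ the following are equivalent.

\noindent
(i) The Cauchy problem \eqref{IVP} has a smooth solution on $[0,T)\times M$.

\noindent
(ii) For each $x\in M$ there is an open interval $I\ni0$ such that $Q_{x,T}(a)\ge0$ for all $a$ supported in $I$.

\noindent
(iii) For each $x\in M$ there is a holomorphic map $\Sigma_T\to\DD$ with boundary value $\mu_x(t)$ at $it$ for all $t$ near $0$.

\noindent
Thus, if $T(x)\in[0,\infty]$ is the supremum of those $T$ for which the condition in (ii) holds at $x$, then
\begin{equation}\label{Formula}
\Tsp=\inf_{x\in M}T(x).
\end{equation}
\end{maintheo}

The number $T(x)$ depends only on the germ of the data at $x$. Nothing is assumed about continuation of orbits, about invertibility, or about regularity in $x$ of the maps in (iii). All three follow from positivity. For toric data, \eqref{Formula} is the formula for the convex lifespan (\S\ref{Toric}).

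The proof has three steps. First, (ii) and (iii) are equivalent by a Loewner type theorem (\S\ref{Positivity}). Second, the maps in (iii) are bounded, because $\DD$ is, and this forces them to be smooth in $x$ (\S\ref{Regularity}). Third, they define integrable complex structures $J_s$ on the fixed symplectic manifold $(M,\omega)$, and the flow of $J_sX$ produces the geodesic (\S\ref{Existence}). The construction is explicit, see \eqref{Carleman} and \eqref{Solution}.

\subsection{Estimates and local solvability}

The problem \eqref{IVP} is ill-posed \cite{RZ3}. Nevertheless, existence up to time $T$ controls the solution at all earlier times.

\begin{maincor}\label{Stability}
(i) For fixed $\omega$, the lifespan is an upper semicontinuous function of the smooth data $(J,f)$ in the $C^0\times C^2$ topology.

\noindent
(ii) Fix $(M,J,\omega)$, $0<T'<T$ and $k$. There exist $N$ and $\beta>0$, and for each $\Lambda$ a constant $C$, with the following property. If $f,\tilde f$ have $C^N$ norm at most $\Lambda$ and lifespan at least $T$, then on $[0,T']\times M$
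$$
\omega_s\ge C^{-1}\omega,\qquad \|\varphi\|_{C^k}\le C,\qquad
\|\varphi-\tilde\varphi\|_{C^k}\le C\|f-\tilde f\|_{C^0}^\beta .
$$
\end{maincor}

On symmetric time intervals the criterion becomes a sequence of pointwise differential inequalities. Expand the formal Taylor series of $\mu_x(t)$ at $0$ as $\sum_{k\ge1}c_k(x,T)w^k$, where $w=i\tanh(\pi t/4T)$, and put $c_k=0$ for $k\le0$. Each $c_k$ depends on a finite jet of the data at $x$.

\begin{maintheo}\label{TwoSided}
For $0<T<\infty$, the problem \eqref{IVP} has a smooth solution on $(-T,T)\times M$ if and only if all the block Toeplitz matrices
$$
\big(c_{j-l}(x,T)\big)_{j,l=0}^N,\qquad x\in M,\quad N\ge1,
$$
have norm at most $1$. It has a smooth solution on some interval $(-\epsilon,\epsilon)$ if and only if $\sup_M|\mathcal L_X^kJ|\le C^{k+1}k!$ for some $C$ and all $k$.
\end{maintheo}

The case $N=1$ reads $T\|\bar\partial X^{1,0}\|\le\pi/4$. Hence a smooth geodesic line comes from a holomorphic vector field (cf.\ \cite{B}). The general local existence theorem previously available requires real-analytic data, see \cite[\S1.1]{DZ}.

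\subsection{Geodesic rays}

Which directions yield smooth rays is asked in \cite[\S1.3]{RZ2}. Theorem \ref{Main} with $T=\infty$ gives a criterion in every dimension, and the criterion strongly restricts the dynamics.

\begin{maintheo}\label{Dynamics}
(i) If $0<T=\Tsp<\infty$, then $\|dh_t\|\le Ce^{\pi|t|/2T}$. Consequently
$\Tsp\le\pi/(2\lambda)$ for every positive Lyapunov exponent $\lambda$ of $h_t$.

\noindent
(ii) If $\Tsp=\infty$, then $\|dh_t\|\le C(1+|t|)$, and $h_t$ has zero topological entropy. On any region with action-angle variables for $f$, the function $f$ is locally concave in the actions, whether or not $J$ is torus invariant.
\end{maintheo}

In dimension one the directions can be listed.

\begin{maintheo}\label{Surfaces}
Let $n=1$. Then $\Tsp=\infty$ if and only if every component $U$ of $\{f<\max f\}$ contains exactly one critical point $p$, and the sets $D_c:=U\cap\{f<c\}$, $f(p)<c<\max f$, are discs such that

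\noindent
(a) $\int_{D_c}u\,\omega=u(p)\int_{D_c}\omega$ for every $u$ harmonic near $\overline{D_c}$;

\noindent
(b) the area $\int_{D_c}\omega$ is a convex function of $c$.
\end{maintheo}

Condition (a) says that the $D_c$ form the Hele-Shaw flow issuing from $p$. So on any compact Riemann surface, every smooth ray consists of disjoint Hele-Shaw flows, each reparametrized by a convex function. In particular, it is governed by circle actions on a dense open set. In higher dimensions the orbit closures need not even be tori.

\begin{maintheo}\label{Solenoid}
There is a K\"ahler structure on $S^2\times S^2$ and a smooth $f$ with $\Tsp=\infty$ whose Hamiltonian flow has a minimal set homeomorphic to a solenoid.
\end{maintheo}

All of our results concern smooth solutions. We do not determine the lifespan of weak solutions, and for $n\ge2$ we have the criterion of Theorem \ref{Main} but no list like that of Theorem \ref{Surfaces}.

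\subsection{Earlier work}

Fixing $\omega$ and moving $J$ is part of the picture of \cite{S,D}. For real-analytic data and short time it is developed in \cite{BLU,MN}. Holomorphic maps into Siegel space built from Jacobi fields are central to the theory of adapted complex structures \cite{LS,HK}. The linearized problem at a critical point of $f$ underlies the obstructions to the Dirichlet problem in \cite{LV,Da}.

Lemma \ref{Loewner} is a matrix form of a theorem of Rosenblum and Rovnyak \cite{RR}, and we include its proof. Theorem \ref{Dynamics}(i) uses the Schwarz lemma on a strip much as the bound on chaos of \cite{MSS} does. The link between the HCMA and the Hele-Shaw flow is due to Ross and Witt Nystr\"om \cite{RW1,RW2}, who used it to construct smooth rays. The main new point in Theorem \ref{Surfaces} is that all smooth rays arise from Hele-Shaw flows.

\section{Background}\label{Background}

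We put $g=\omega(\cdot,J\cdot)$ and $d^cu=-du\circ J$. Then $\nabla f=JX$ and $\mathcal L_{\nabla u}\omega=dd^cu$.

\subsection{The Siegel disc}

Let $e_1,\dots,e_n$ be a unitary frame of $T^{1,0}_xM$. The $\omega$-compatible complex structures on $T_xM$ are parametrized by $\DD$: the structure attached to $\mu$ has $(0,1)$-space spanned by
\begin{equation}\label{Frame}
V_k=\bar e_k-\sum_j\mu_{jk}e_j .
\end{equation}
Linear symplectic maps act biholomorphically on $\DD$. They therefore preserve its Kobayashi distance $\delta$, which satisfies $\delta(0,\mu)=\tanh^{-1}\|\mu\|$.

In unitary frames along the orbit of $x$, the symplectic condition gives
\begin{equation}\label{Blocks}
dh_t=\begin{pmatrix}A(t)&B(t)\\ \bar B(t)&\bar A(t)\end{pmatrix},\qquad
(dh_t)^{-1}=\begin{pmatrix}A(t)^*&-B(t)^T\\ -B(t)^*&A(t)^T\end{pmatrix}.
\end{equation}
The structure $(h_t^*J)_x$ corresponds to $\mu_x(t)=A(t)^{-1}B(t)$. By polar decomposition,
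\begin{equation}\label{Norm}
\log\|dh_t(x)\|=\delta\big(J_x,(h_t^*J)_x\big).
\end{equation}

\subsection{The complex structures of a geodesic}

The next lemma restates the Monge--Amp\`ere foliation of \cite{S,D}. It shows that (i) implies (iii) in Theorem \ref{Main}.

\begin{lem}\label{Necessity}
Let $\varphi_s$ solve \eqref{IVP} smoothly on an interval containing $0$. Let $\Phi_s$ be the flow of $-\nabla^{\omega_s}\dot\varphi_s$, and put $\Phi_{s+it}:=\Phi_s\circ h_t$. Then
$$
\Phi_\tau^*\omega_s=\omega,\qquad \dot\varphi_s\circ\Phi_\tau=f .
$$
For each $x$, both $\Phi_\tau(x)\in M$ and $J_\tau(x):=(\Phi_\tau^*J)_x\in\DD$ are holomorphic in $\tau$. Moreover $\Phi_s^{-1}$ is the flow of $J_sX$.
\end{lem}

\begin{proof}
The $s$-derivatives of $\Phi_s^*\omega_s$ and $\dot\varphi_s\circ\Phi_s$ vanish by \eqref{IVP}, and $h_t$ preserves $\omega$ and $f$. This gives the two identities. Hence $\Phi_s$ carries $X$ to $-J\nabla\dot\varphi_s$, and $J_sX$ to $\nabla\dot\varphi_s$. The first fact says that $\partial_t\Phi_\tau=J\partial_s\Phi_\tau$. The second gives the last assertion.

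If $z$ is a holomorphic chart near $\Phi_\tau(x)$, then $d_x(z\circ\Phi_\tau)$ is holomorphic in $\tau$. Its kernel in $T_xM\otimes\CC$ is the $(0,1)$-space of $J_\tau(x)$.
\end{proof}

\section{The torus invariant case}\label{Toric}

Before turning to the proof we compute $T(x)$ in the setting of \cite{RZ2}. Let $(y,\theta)$ be coordinates with $\omega=\sum d\theta_j\wedge dy_j$. A compatible complex structure has as $(1,0)$-forms the components of
\begin{equation}\label{Z}
Z\,dy-i\,d\theta,\qquad Z=Z^T,\quad \Re Z>0 .
\end{equation}
This is the half-space model of $\DD$. If $f=f(y)$, then $h_t(y,\theta)=(y,\theta+tf'(y))$. So if $J$ is given by $Z_0$, then $(h_t^*J)_x$ is given by
\begin{equation}\label{Shear}
Z_0(h_t(x))-itf''(y).
\end{equation}

Suppose that $Z_0$ is independent of $\theta$. Then \eqref{Shear} extends to $Z_0-\tau f''$, and
\begin{equation}\label{ToricT}
T(x)=\sup\{s\ge0:\ \Re Z_0(y)-sf''(y)>0\}.
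\end{equation}
On a toric manifold $Z_0=\nabla^2u_0$ and $f=-\dot u_0$, so the infimum of \eqref{ToricT} is the convex lifespan. Loss of convexity of $u_0+s\dot u_0$ is thus the exit of a holomorphic curve from $\DD$, and in this form it makes sense without symmetry.

\section{Positivity and holomorphic extension}\label{Positivity}

Let $H^2\subset L^2(\partial\Sigma_T;\CC^n)$ be the Hardy space of $\Sigma_T$, with orthogonal projection $\Pi$. By conformal mapping from the half-plane, its reproducing kernel is
$$
S(\tau,\tau')=\frac1{4T\sin\big(\pi(\tau+\bar\tau')/2T\big)},
$$
read as $1/(2\pi(\tau+\bar\tau'))$ when $T=\infty$. Regard $u\in C_c^\infty(\RR;\CC^n)$ as a function on $i\RR\subset\partial\Sigma_T$, extended by zero. The Plemelj formula gives
$$
2\pi\|\Pi u\|^2=\pi\int|u|^2dt-i\;{\rm p.v.}\!\iint
\frac{\langle u(t'),u(t)\rangle}{\sigma_T(t-t')}\,dt\,dt' .
$$
By \eqref{Blocks}, the upper left block of $dh_{t-t'}=dh_t\circ(dh_{t'})^{-1}$ is $A(t)A(t')^*-B(t)B(t')^*$, which is the identity when $t=t'$. With $u=A^*a$, so that $B^*a=\mu_x^*u$, we obtain
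\begin{equation}\label{QP}
Q_{x,T}(a)=2\pi\big(\|\Pi u\|^2-\|\Pi(\mu_x^*u)\|^2\big).
\end{equation}

\begin{lem}\label{Loewner}
Let $I$ be an open interval. Then $Q_{x,T}\ge0$ on fields supported in $I$ if and only if there is a holomorphic $m:\Sigma_T\to\DD$ that extends continuously to $iI$ with $m(it)=\mu_x(t)$. Such an $m$ is unique.
\end{lem}

\begin{proof}
We use repeatedly that a holomorphic function of bounded characteristic is determined by its boundary values on $iI$. This gives uniqueness.

If $m$ exists, multiplication by $m$ is a contraction of $H^2$. Its adjoint sends $\Pi u$ to $\Pi(\mu_x^*u)$, so \eqref{QP} is nonnegative.

Conversely, assume that \eqref{QP} is nonnegative. The vectors $\Pi u$ with $u\in C_c^\infty(I;\CC^n)$ are dense in $H^2$, since an element orthogonal to them vanishes on $iI$. So $\Pi u\mapsto\Pi(\mu_x^*u)$ extends to a contraction $K$ of $H^2$. For $F\in H^2$,
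$$
(K^*F,u)=(F,K\Pi u)=(\mu_xF,u),
$$
that is, $K^*F=\mu_xF$ almost everywhere on $iI$.

Put $F_0=1/(1+\tau)$, and define a holomorphic matrix $m$ by $m\xi=K^*(F_0\xi)/F_0$ for $\xi\in\CC^n$. For every $F\in H^2$, the functions $mF$ and $K^*F$ agree on $iI$, hence everywhere. Therefore $K$ sends $S(\cdot,\tau)\xi$ to $S(\cdot,\tau)m(\tau)^*\xi$, and $\|m\|\le1$.

Being bounded, with continuous boundary values on $iI$, the function $m$ is continuous up to $iI$. It is symmetric because $\mu_x$ is. Finally $\|m\|$ is subharmonic and less than $1$ near $iI$, so $\|m\|<1$ throughout.
\end{proof}

This proves the equivalence of (ii) and (iii).

\section{Regularity of the extension}\label{Regularity}

Assume (iii). Denote the extension at $x$ by $\mu(x,\tau)$, and the corresponding complex structure on $T_xM$ by $J_\tau(x)$. So far the intervals $I$ depend on $x$, and $J_\tau$ is not known even to be continuous on $M$.

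\begin{lem}\label{Equivariance}
For every $x$, the map $\tau\mapsto J_\tau(x)$ extends continuously to the whole imaginary axis, with $J_{it}=h_t^*J$. Moreover $J_{\tau+ir}=h_r^*J_\tau$ for $r\in\RR$.
\end{lem}

\begin{proof}
The map $F_r(\tau):=(h_r^*J_{\tau-ir})_x$ is holomorphic from $\Sigma_T$ to $\DD$. By (iii) at the point $h_r(x)$, it has boundary value $(h_t^*J)_x$ at $it$ for $t$ in an open interval $I_r\ni r$. If $r'\in I_r$, then $I_r$ and $I_{r'}$ overlap, so $F_{r'}=F_r$ by uniqueness. Thus $F_r$ is locally constant in $r$, and so independent of $r$.
\end{proof}

\begin{prop}\label{Smooth}
The family $J_\tau$ is smooth on $M\times\{0\le\Re\tau<T\}$. For $T'<T$, the $C^k$ norm of $J_s$ on $M\times[0,T']$ is bounded in terms of $k,T',T$, the K\"ahler manifold, and $\|f\|_{C^N}$ with $N=N(k,T',T)$.
\end{prop}

\begin{proof}
Work in a coordinate ball with a smooth unitary frame. Let $\rho(\tau)$ be the harmonic measure of $i(-1,1)$ in $\Sigma_T$. Fix $T''\in(T',T)$. There is $\rho_0\in(0,1)$ such that $\rho\ge\rho_0$ on
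$$
R:=\{0\le s\le T'',\ |t|\le1/2\}.
$$

By \eqref{Norm}, $\|\mu_x(t)\|\le1-c$ for $|t|\le1$, where $c>0$ depends only on $\|f\|_{C^2}$ and the manifold. Since $1-\|\mu(x,\cdot)\|$ is positive and superharmonic,
\begin{equation}\label{Inside}
\|\mu(x,\tau)\|\le1-c\rho_0\qquad\hbox{for }\tau\in R .
\end{equation}
It therefore suffices to bound the derivatives of $\mu$.

Let $\Delta_v^p$ be the $p$-th difference in $x$ with small step $v$. The function $\tau\mapsto\Delta_v^p\mu(x,\tau)$ is holomorphic and bounded by $2^p$. On $i(-1,1)$ it is bounded by $C_p|v|^p$, because there $\mu$ is the Beltrami coefficient of a smooth flow. The two constants theorem gives
\begin{equation}\label{Differences}
\|\Delta_v^p\mu(x,\tau)\|\le C_p'\,|v|^{p\rho_0}\qquad\hbox{for }\tau\in R .
\end{equation}
The case $p=1$ shows that $\mu$ is continuous in $x$, uniformly on $R$, hence jointly continuous.

A bounded continuous function whose $p$-th differences are $O(|v|^\gamma)$, with $0<\gamma<p$, lies locally in the H\"older--Zygmund class of order $\gamma$, with a corresponding estimate \cite{Tr}. Since $p$ is arbitrary, \eqref{Differences} bounds every $\partial_x^\alpha\mu$ on a smaller ball, uniformly on $R$.

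These derivatives are then uniform limits of difference quotients. So they are holomorphic in $\tau$ and continuous up to $s=0$, where they equal the smooth functions $\partial_x^\alpha\mu_x(t)$. Cauchy estimates in the interior, and boundary Schauder estimates for harmonic functions at $s=0$, bound all their $\tau$-derivatives for $0\le s\le T'$ and $|t|\le1/4$. Lemma \ref{Equivariance} gives smoothness for the remaining $t$.
\end{proof}

The extension is given by a formula of Carleman--Goluzin--Krylov type \cite{GK}. Let $\Theta$ be holomorphic with $\Re\Theta=\rho$, and let $p_\tau(t)\,dt$ be harmonic measure on $i\RR$ seen from $\tau$. The Poisson formula for the bounded function $e^{N\Theta}\mu$ yields
\begin{equation}\label{Carleman}
\mu(x,\tau)=\lim_{N\to\infty}\int_{-1}^1
e^{N(\Theta(it)-\Theta(\tau))}\mu_x(t)\,p_\tau(t)\,dt ,
\end{equation}
since the rest of the boundary contributes at most $e^{-N\rho(\tau)}$.

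\section{Construction of the geodesic}\label{Existence}

We continue to assume (iii).

\begin{lem}\label{Transport}
The Nijenhuis tensor of $J_s$ vanishes, and
$\partial_sJ_s+\mathcal L_{J_sX}J_s=0$.
\end{lem}

\begin{proof}
The fields \eqref{Frame} span a Lagrangian subbundle of $TM\otimes\CC$. It is therefore involutive exactly when all $\omega([V_j,V_k],V_l)$ vanish. These functions are holomorphic in $\tau$ and continuous up to $i\RR$. They vanish on $i\RR$, where $J_{it}=h_t^*J$, hence everywhere. In particular
\begin{equation}\label{Nijenhuis}
\mathcal L_{J_sX}J_s=J_s\,\mathcal L_XJ_s .
\end{equation}

Apply $\partial_s+i\partial_t$ to $J_\tau V_k=-iV_k$. As $V_k$ is holomorphic in $\tau$, we get $(\partial_sJ_\tau)V_k=-i(\partial_tJ_\tau)V_k$. The vector $(\partial_tJ_\tau)V_k$ is of type $(1,0)$, since $\partial_tJ_\tau$ anticommutes with $J_\tau$. Thus
$$
\partial_sJ_\tau=-J_\tau\,\partial_tJ_\tau
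$$
on the $V_k$, and by conjugation on all vectors. By Lemma \ref{Equivariance}, $\partial_tJ_\tau=\mathcal L_XJ_\tau$. Now use \eqref{Nijenhuis}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
It remains to show that (iii) implies (i). Let $\Psi_s$ be the flow of the time-dependent field $J_sX$, with $\Psi_0={\rm id}$. It exists for $s\in[0,T)$ because $M$ is compact. Define
\begin{equation}\label{Solution}
\varphi_s:=\int_0^sf\circ\Psi_r\,dr .
\end{equation}
By Lemma \ref{Transport}, $\Psi_s^*J_s=J$. Hence $\omega_s:=\Psi_s^*\omega$ is a K\"ahler form on $(M,J)$. Since $\iota_{J_sX}\omega=-df\circ J_s$,
$$
\partial_s\omega_s=-d\,\Psi_s^*(df\circ J_s)=dd^c(f\circ\Psi_s),
$$
so $\omega_s=\omega+dd^c\varphi_s$. Finally, $J_sX$ is the gradient of $f$ for the metric $\omega(\cdot,J_s\cdot)$, which $\Psi_s$ pulls back to the metric of $\omega_s$. Therefore
$$
\ddot\varphi_s=df(J_sX)\circ\Psi_s=|\nabla\dot\varphi_s|_{\omega_s}^2 .
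$$
This proves (i), and \eqref{Formula} follows.
\end{proof}

By Lemma \ref{Necessity} and the uniqueness in Lemma \ref{Loewner}, every smooth solution is given by \eqref{Solution}. This recovers the uniqueness of smooth solutions proved in \cite{RZ3}.

By Lemmas \ref{Loewner} and \ref{Equivariance}, $\Tsp\ge T$ is also equivalent to nonnegativity of \eqref{QP} for all $x$ and all $u\in C_c^\infty(\RR;\CC^n)$. This inequality survives locally uniform limits of the functions $\mu_x$. In particular:

\begin{lem}\label{Dense}
Suppose that for $x$ in a dense subset of $M$ there is a holomorphic map $\Sigma_T\to\DD$ with boundary values $\mu_x$ on the whole imaginary axis. Then $\Tsp\ge T$.
\end{lem}

\begin{proof}[Proof of Corollary \ref{Stability}]
If $(J,f)$ converges in $C^0\times C^2$, then each $\mu_x$ converges locally uniformly in $t$. So (i) follows from the remark just made.

In (ii), the first two bounds follow from Proposition \ref{Smooth}, \eqref{Inside} and \eqref{Solution}. The two constants theorem applied to $\mu-\tilde\mu$ gives
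$$
\|J_s-\tilde J_s\|_{C^0}\le C\|f-\tilde f\|_{C^2}^{\rho_0}.
$$
By Gr\"onwall's inequality the same bound holds for the distance between $\Psi_s$ and $\tilde\Psi_s$, hence for $\|\varphi-\tilde\varphi\|_{C^0}$. Interpolate with the $C^{k+1}$ bounds on $\varphi,\tilde\varphi$ and the $C^3$ bounds on $f,\tilde f$.
\end{proof}

\section{Symmetric time intervals}

\begin{proof}[Proof of Theorem \ref{TwoSided}]
A solution on $(-T,T)$ exists if and only if each $\mu_x$ extends from a neighborhood of $0$ in $i\RR$ to a holomorphic map $\{|\Re\tau|<T\}\to\DD$. Necessity is Lemma \ref{Necessity}. For sufficiency apply \S\ref{Regularity} to $f$ and to $-f$. The $x$-derivatives of $\mu$ are then locally bounded and holomorphic across $i\RR$. So $J_\tau$ is smooth on the two-sided strip, and \eqref{Solution} applies for $|s|<T$.

The map $w=\tan(\pi\tau/4T)$ takes this strip onto the unit disc. By Schur's theorem, a formal matrix power series converges on the disc to a function of norm at most $1$ exactly when its Toeplitz matrices are contractions. This proves necessity of the inequalities.

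Conversely, assume the inequalities. Then $\sum c_kw^k$ converges, and it takes values in $\DD$ because $c_0=0$. We must check that its sum is $\mu_x$. By the Cauchy estimates, the $k$-th Taylor coefficient of $\mu_x$ at $0$ is $O(C^k)$, uniformly in $x$. The complex structure is a real-analytic function of $\mu$, so with a larger $C$
\begin{equation}\label{Analytic}
\sup_M|\mathcal L_X^kJ|=\sup_M\big|\partial_t^k|_{t=0}\,h_t^*J\big|\le C^{k+1}k! .
\end{equation}
Since $\partial_t^kh_t^*J=h_t^*\mathcal L_X^kJ$, this makes $h_t^*J$ real-analytic in $t$. Hence $\mu_x$ is the sum of its Taylor series near $0$.

For the last assertion, we have just shown that solvability implies \eqref{Analytic}. If \eqref{Analytic} holds, then $\tau=it\mapsto(h_t^*J)_x$ extends holomorphically, with values in $\DD$, to a disc $|\tau|<\epsilon$ independent of $x$. Transporting the extension at $h_r(x)$ by $dh_r$ gives an extension to $|\tau-ir|<\epsilon$. These agree on overlaps, and cover $\{|\Re\tau|<\epsilon\}$.
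\end{proof}

\section{Growth of the Hamiltonian flow}

\begin{proof}[Proof of Theorem \ref{Dynamics}]
Fix $s\in(0,T)$, where $T=\Tsp$. By \eqref{Norm}, the identity $J_{s+it}=h_t^*J_s$, and the invariance of $\delta$,
$$
\log\|dh_t(x)\|\le2\max_M\delta(J,J_s)+\delta\big(J_s(x),J_{s+it}(x)\big).
$$
Holomorphic maps do not increase the Kobayashi distance. So the last term is at most the distance from $s$ to $s+it$ in $\Sigma_T$.

For $T<\infty$ and $s=T/2$ this distance is $\pi|t|/2T$. For $T=\infty$ and $s=1$ it is $\sinh^{-1}(|t|/2)\le\log(1+|t|)$. This proves both growth bounds. In the second case all Lyapunov exponents vanish, so the topological entropy is zero by Ruelle's inequality and the variational principle.

Let $T=\infty$, and let $x$ lie in a region with action-angle variables $(y,\theta)$ and $f=f(y)$. Write $J_\tau(x)$ as $Z(\tau)$ in the model \eqref{Z}, and put $m=\xi^TZ\xi$ for $\xi\in\RR^n$. Then $\Re m\ge0$. The orbit of $x$ stays on a compact torus, so \eqref{Shear} gives
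$$
m(it)=O(1)-it\,\xi^Tf''\xi .
$$
By the Herglotz representation there is $b\ge0$ such that $m-b\tau$ has bounded real part. Its boundary values then lie in $L^2(dt/(1+t^2))$. This forces $\xi^Tf''\xi=-b\le0$.
\end{proof}

\section{Geodesic rays on Riemann surfaces}

We prove the two directions of Theorem \ref{Surfaces} separately.

\begin{lem}
If $n=1$ and $\Tsp=\infty$, then $f$ has the form described in Theorem \ref{Surfaces}.
\end{lem}

\begin{proof}
{\it First step: sublevel sets are discs.}
Let $c$ be a regular value of $f$, and let $\gamma\subset U$ be a component of $\{f=c\}$. It is a closed orbit, of period $P$ say. For $x\in\gamma$, Lemma \ref{Necessity} gives
$$
\Phi_\tau(x)=F(e^{-2\pi\tau/P}),
$$
with $F$ holomorphic on the punctured unit disc and smooth up to the circle.

At a point of $\Phi_s(\gamma)$ we have $\dot\varphi_s=c$ and $\ddot\varphi_s=|\nabla\dot\varphi_s|^2>0$. As $\ddot\varphi\ge0$ always, at that point $\dot\varphi_r<c$ for $r<s$ and $\dot\varphi_r>c$ for $r>s$. So the curves $\Phi_s(\gamma)$ are disjoint, and $F$ is injective. The composition of $F$ with a nonconstant meromorphic function has finite valence, so by Picard's theorem $F$ extends over $0$. It is then a conformal map onto a disc $D$ bounded by $\gamma$. Call $F(0)$ the center of $D$.

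We have $f=\dot\varphi_0<c$ on $D\setminus\{F(0)\}$. The same holds at the center, which would otherwise be a critical point at level $c$. Thus every component of $U\cap\{f<c\}$ is a disc of this kind.

If $z\in\Phi_s(D)$, the path $\Phi_r^{-1}(z)$, $0\le r\le s$, stays in $\{f<c\}$ and ends in $D$. Hence $\Phi_s(D)\subset D$. Since $\Phi_s(D)$ is bounded by $\Phi_s(\gamma)$,
\begin{equation}\label{Shrink}
\Phi_s(D)=F\big(\{|\zeta|<e^{-2\pi s/P}\}\big).
\end{equation}

{\it Second step: the discs are nested.}
Suppose $D'\subset D$ are two such discs, with periods $P'$ and $P$. Then $\Phi_s(D')\subset\Phi_s(D)$. Letting $s\to\infty$ in \eqref{Shrink}, we find that they have the same center and that $P'\le P$.

Since $U$ is connected and regular values are dense, any two of the discs lie in a third. So all have the same center $p$. Therefore $f(p)=\min_Uf$, the set $D_c$ is a single disc for each regular value $c\in(f(p),\max f)$, and its period $P(c)$ is nondecreasing.

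{\it Third step: critical points.}
Fix such a regular value $c_1$. For regular $c\le c_1$ the periods are bounded, so $|X|$ varies along $\partial D_c$ by a bounded factor. Working in the fixed disc $\overline{D_{c_1}}$, we get
$$
\operatorname{diam}D_c\le C\operatorname{length}(\partial D_c)\le C'\min_{\partial D_c}|X| .
$$
Suppose a critical point $q\in D_{c_1}$ is a limit of noncritical points. Then it is a limit of points on curves $\partial D_c$ with $c$ regular. The diameters of these discs tend to $0$, so $q=p$. The critical set is thus open and closed in the connected set $D_{c_1}\setminus\{p\}$. It avoids a neighborhood of $\partial D_{c_1}$, so it is empty.

Finally, the coarea formula gives
\begin{equation}\label{Coarea}
\frac d{dc}\int_{D_c}u\,\omega=\int_0^{P(c)}u(h_t(x))\,dt,\qquad x\in\partial D_c .
\end{equation}
With $u=1$ this proves (b). For harmonic $u$ and almost every $c$, the right side is $P(c)u(p)$, by the mean value property of $u\circ F$. Integration gives (a).
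\end{proof}

\begin{lem}
If $n=1$ and $f$ has the form described in Theorem \ref{Surfaces}, then $\Tsp=\infty$.
\end{lem}

\begin{proof}
Differentiate (a) using \eqref{Coarea}. Functions harmonic near $\overline{D_c}$ are dense in $C^0(\partial D_c)$, so $dt/P(c)$ is the harmonic measure of $D_c$ seen from $p$.

Let $x_c\in\partial D_c$ be a short smooth transversal. Choose a holomorphic coordinate $z$ on a larger disc $D_{c_1}$, with $z(p)=0$. The field $X=-J\nabla f$ runs clockwise. So the Riemann map $F_c$ of $z(D_c)$ with $F_c(0)=0$ and $F_c(1)=z(x_c)$ satisfies
$$
z(h_t(x_c))=F_c(e^{-2\pi it/P(c)}).
$$
In particular $F_c(\zeta)$ is smooth in $(c,\zeta)$ for $|\zeta|\le1$, and $F_c'\ne0$ there.

Use $(c,\theta)\mapsto h_\theta(x_c)$ as local coordinates, so that $\omega=d\theta\wedge dc$. The $(1,0)$-forms of $h_t^*J$ are spanned by $d(z\circ h_t)$. At $x_c$ this form is a multiple of $Z(it)\,dc-i\,d\theta$, where
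$$
Z(\tau)=\frac P{2\pi}\,\frac{\partial_cF_c(\zeta)}{\zeta F_c'(\zeta)}+\frac{P'(c)}{P}\,\tau,
\qquad \zeta=e^{-2\pi\tau/P}.
$$
The first term is holomorphic in the unit disc, because $F_c(0)=0$ for all $c$. Its real part on the unit circle is $\Re Z(it)>0$, so its real part is positive inside. By (b), $P'\ge0$. Hence $\Re Z>0$ on the right half-plane.

We have found the extension at every noncritical point of $f$. In the interior of $\{f=\max f\}$ we have $\mu_x=0$. These two sets together are dense, and Lemma \ref{Dense} applies.
\end{proof}

\section{A ray with a solenoid}

Since the criterion is local, a ray can be modified inside an invariant open set using symmetries that exist only there. By Corollary \ref{Stability}(i) this can be done infinitely often.

Fix a smooth concave nondecreasing function $\chi$ with $\chi(v)=v$ for $v\le1$ and $\chi$ constant for $v\ge5/4$. Let $J$ be a complex structure compatible with a fixed $\omega$ on $S^2\times S^2$, and let $F$ be a smooth function. A {\it tube} for $(J,F)$ is an open set
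$$
N\cong\RR/\ell\ZZ\times(a,b)\times\{|z|<r\},\qquad a<\tfrac12,\quad b>\tfrac32,
$$
with coordinates $(\theta,u,z)$, on which $F=u$ and the K\"ahler structure is the standard flat one in the holomorphic coordinates $(u-i\theta,z)$. Call $(J,F,N)$ {\it admissible} if $N$ is a tube and $\chi\circ F$ has infinite lifespan.

\begin{lem}\label{Step}
If $(J,F,N)$ is admissible, there is an admissible $(J',F',N')$ with the following properties.

\noindent
(i) $(J',F')$ is arbitrarily $C^\infty$ close to $(J,F)$, and equal to it outside a compact subset of $N$.

\noindent
(ii) $\overline{N'}\subset N$, and the radius $r'$ is arbitrarily small.

\noindent
(iii) On $N'$, the coordinate $\theta$ is a positive multiple of $\theta'$, and $\theta'\mapsto\theta$ is a covering of circles of degree $q\ge2$.
\end{lem}

\begin{proof}
Write $z=\sqrt{2y}\,e^{-i\vartheta}$. Then $\omega=d\theta\wedge du+d\vartheta\wedge dy$. In the model \eqref{Z}, $J$ is given by the Hessian of
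$$
G=\tfrac12u^2+\tfrac12y\log y .
$$
Choose $a<a_1<a_2<\frac12$ and $\frac32<b_1<b$. Choose $\kappa>0$ with $\kappa(b-a)<r^2/4$, and put $y_0=\kappa(a_2-a_1)/2$. Let $\psi$ be smooth, concave and nondecreasing, with $\psi=0$ on $[0,\infty)$ and $\psi'=1$ on $(-\infty,-y_0]$. Let $\eta(u)$ be a cutoff equal to $1$ for $u\le b_1$ and to $0$ near $b$. For small $\epsilon>0$ put
$$
F'=u+\epsilon\,\eta(u)\,\psi\big(y-\kappa(u-a_1)\big).
$$
Then $F'-F$ has compact support in $N$. On the rectangle $R=(a_2,b_1)\times(0,y_0)$ we have
$$
F'=(1-\epsilon\kappa)u+\epsilon y+{\rm const}.
$$

Take $\beta\in C_c^\infty(R)$ equal to $1$ on an open rectangle $R'$ whose $u$-range contains $[\frac12,\frac32]$. Define $J'$ by the Hessian of
$$
G'=G+\tfrac12\beta\,(F'^2-u^2).
$$
It is compatible with $\omega$ for small $\epsilon$. It is integrable because the forms \eqref{Z} are closed. Property (i) holds as $\epsilon\to0$.

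We check that $\chi\circ F'$ has infinite lifespan. On $N$ the new data are torus invariant. The function $\chi\circ F'$ is concave in $(u,y)$ for $u<b_1$, and constant for $u>\frac32$. So \S\ref{Toric} gives the extension to the half-plane at all points of $N$ with $y>0$. Outside a compact torus invariant subset of $N$, the data and the flow are unchanged. Lemma \ref{Dense} applies.

Over $R'$ introduce
$$
u'=F',\qquad \theta'=\frac\theta{1-\epsilon\kappa},\qquad \vartheta'=\vartheta-\epsilon\theta' .
$$
Then $\omega=d\theta'\wedge du'+d\vartheta'\wedge dy$ and $G'=\frac12u'^2+\frac12y\log y$. So the structure is the standard flat one in the coordinates $u'-i\theta'$ and $z'=\sqrt{2y}\,e^{-i\vartheta'}$.

Choose $\epsilon$ with $\epsilon\ell/(1-\epsilon\kappa)=2\pi/q$ for a large integer $q$. One turn in $\theta$ then rotates $z'$ by $2\pi/q$. Take a small round disc in the $z'$-plane, lying over the $y$-range of $R'$, whose $q$ rotates have disjoint closures. Together with an interval of $u'$ slightly larger than $[\frac12,\frac32]$, it sweeps out an embedded tube $N'$ with $\ell'=q\ell/(1-\epsilon\kappa)$. This tube satisfies (ii) and (iii).
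\end{proof}

\begin{proof}[Proof of Theorem \ref{Solenoid}]
Start with a product of two rotationally symmetric spheres. Let the first contain a flat cylinder $\{0<u<2\}$, and the second a flat disc about a pole. Let $F_0=u$ be the moment map of the first factor, and $N_0$ the product of the cylinder and the disc. By \S\ref{Toric} and Lemma \ref{Dense} this triple is admissible.

Apply Lemma \ref{Step} repeatedly to get $(J^{(j)},F_j,N_j)$, with degrees $q_j\ge2$ and radii $r_j\to0$. Make the successive changes so small that $(J^{(j)},F_j)$ converges in $C^\infty$ to a pair $(J,F)$, with $J$ compatible with $\omega$, and that on each $N_j$
$$
|F-u_j|<2^{-j-3},\qquad |\partial F/\partial u_j-1|<\tfrac12 .
$$
The limit $J$ is integrable. By Corollary \ref{Stability}(i), $f=\chi\circ F$ has infinite lifespan.

Put $K_j=N_j\cap\{F=\frac34\}$. This is a graph over $(\theta_j,z_j)$, hence an open solid torus, and $\overline{K_{j+1}}\subset K_j$. It is invariant under the flow, because $F=u_j$ outside a compact subset of $N_j$. Near $K_j$ we have $f=F$, so along the flow $\theta_j$ increases with speed $\partial F/\partial u_j>\frac12$.

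By Lemma \ref{Step}(iii), the section $K_j\cap\{\theta_0=0\}$ consists of $m_j=q_0\cdots q_{j-1}$ disjoint discs. The return map permutes them cyclically, and their diameters tend to $0$ as $j\to\infty$. Hence the compact invariant set $K=\bigcap K_j$ meets $\{\theta_0=0\}$ in a copy of $\varprojlim\ZZ/m_j\ZZ$, on which the return map is addition of $1$. So $K$ is the suspension of an adding machine. It is a solenoid, and the flow on it is minimal.
\end{proof}

\end{document}
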